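\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{remark}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\newtheorem*{known}{Theorem}

\newcommand{\eps}{\varepsilon}
\newcommand{\T}{{\mathbb T}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Obig}{{\mathcal O}}
\newcommand{\Ccal}{{\mathcal C}}
\newcommand{\Gcal}{{\mathcal G}}
\newcommand{\Acal}{{\mathcal A}}
\newcommand{\Hcal}{{\mathcal H}}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}

\title{$C^1$ KAM Tori Are Smooth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\begin{abstract}
We show that a $C^1$ Lagrangian invariant torus of a $C^\infty$ symplectic map, with non-degenerate torsion and with dynamics $C^1$-conjugate to a translation, is a $C^\infty$ submanifold, whatever its frequency. If the frequency is Diophantine with exponent $\tau$, the conjugacy is $C^\infty$ as well. For $C^r$ maps we obtain all exponents below $(r+1)/2$ and $r-2\tau$ respectively, and these bounds cannot be raised in general.
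\end{abstract}

\section{Introduction}

We call a vector $\rho\in\R^d$ Diophantine, and write $\rho\in D_\tau$, when $\dist(\nu\cdot\rho,\Z)\ge c|\nu|^{-\tau}$ for some $c>0$ and all $\nu\in\Z^d\setminus\{0\}$. This forces $\tau\ge d$.

Let $F$ be a symplectic diffeomorphism of a manifold $(M,\Omega)$ of dimension $2d$, and let $K:\T^d=\R^d/\Z^d\to M$ be a Lagrangian $C^1$ embedding such that
\begin{equation}\label{eq:K}
F(K(\theta))=K(\theta+\rho).
\end{equation}
Choose continuous linear maps $L(\theta):\R^d\to T_{K(\theta)}M$ with $\Omega(DK\,a,L\,b)=a\cdot b$. Since $F$ preserves $\Omega$, there is a continuous matrix function $T$ such that
\begin{equation}\label{eq:T}
DF\,L(\theta)=L(\theta+\rho)+DK(\theta+\rho)\,T(\theta).
\end{equation}
The {\em torsion} is the uniform limit $\bar T(\theta)=\lim\frac1N\sum_{n=0}^{N-1}T(\theta+n\rho)$. Another choice of $L$ changes $T$ by a coboundary and leaves $\bar T$ unchanged. We call $K$ a {\em KAM torus} of frequency $\rho$ if $\bar T(\theta)$ is invertible for every $\theta$. This is Kolmogorov's non-degeneracy condition. We include no arithmetic condition in the term.

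The bootstrap problem of KAM theory asks how much smoothness of $K$ must be assumed in order to conclude that $K$ is as smooth as $F$ permits. The system is not supposed to be close to an integrable one. The answer available so far, obtained in slightly different settings in~\cite{SZ,S,GL}, can be summarized as follows.

\begin{known}[Salamon--Zehnder, Gonz\'alez-Enr\'{\i}quez--de la Llave]
There is a number $\ell=\ell(\tau)$ such that a $C^\ell$ KAM torus of a $C^\infty$ (or analytic) system with frequency in $D_\tau$ is $C^\infty$ (respectively, analytic).
\end{known}

The proofs rest on Newton's method. Their thresholds $\ell(\tau)$ exceed $2\tau$, so they grow with the Diophantine exponent and with the dimension. We show that one derivative always suffices, and that the smoothness of the torus itself requires no arithmetic at all.

\begin{theorem}\label{th:main}
Let $F$ be a $C^r$ symplectic diffeomorphism, $r>1$, and let $K$ be a $C^1$ KAM torus of $F$ with frequency $\rho$.
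\begin{enumerate}
\item[(i)] For every $\rho\in\R^d$, the set $K(\T^d)$ is a $C^k$ submanifold for all $k<(r+1)/2$.
\item[(ii)] If $\rho\in D_\tau$ and $r>2\tau+1$, then $K\in C^\gamma$ for all $\gamma<r-2\tau$.
\end{enumerate}
In particular, if $F\in C^\infty$, then $K(\T^d)$ is $C^\infty$, and so is $K$ when $\rho$ is Diophantine.
\end{theorem}

Neither exponent can be raised in general.

\begin{theorem}\label{th:sharp}
Let $\tau\ge1$ and $r\ge2\tau+1$. Let $\rho\in\R$ belong to $D_\tau$ and satisfy $\liminf_{q\to\infty}q^\tau\dist(q\rho,\Z)<\infty$. Then some area-preserving $C^r$ twist map of $\T^1\times\R$ has a KAM torus $K$ of frequency $\rho$ such that $K\notin C^\gamma$ for every $\gamma>r-2\tau$, and $K(\T^1)$ is not $C^k$ for any $k>r-\tau$.
\end{theorem}

Such $\rho$ exist for every $\tau\ge1$. The choice $\tau=(r-1)/2$ shows that (i) is sharp for each $r\ge3$. We also obtain the following contribution to the classical question of the regularity of invariant curves (see~\cite{H2,FK}).

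\begin{corollary}
Let $\Gamma$ be a continuous graph invariant under a $C^\infty$ exact symplectic twist map of $\T^1\times\R$, with irrational rotation number $\rho$. Then $\Gamma$ is $C^\infty$ in each of the following cases:
\begin{enumerate}
\item[(a)] the dynamics on $\Gamma$ is bi-Lipschitz conjugate to a rotation;
\item[(b)] $\rho\in D_\tau$ and $\Gamma$ is the graph of a $C^s$ function with $s>1+\tau$.
\end{enumerate}
\end{corollary}

For arbitrary frequencies, the closest earlier results known to us are due to M.-C.~Arnaud. She proved that a curve as in (a) is $C^1$~\cite{A2}, and obtained a similar statement for Lagrangian graphs invariant under Tonelli flows~\cite{A1}. For Diophantine frequencies, we know of no earlier bootstrap theorem for KAM tori with a threshold independent of $\tau$. Some hypothesis on $K$ appears to be necessary: computations indicate that the critical golden circle of the standard map has a parametrization with H\"older exponent only about $0.72$~\cite{OP}. We do not decide whether H\"older exponents close to one suffice, and we claim nothing at the endpoints $k=(r+1)/2$ and $\gamma=r-2\tau$.

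The proof shares the idea of a bootstrap with A.~Teplinsky's paper~\cite{T} on circle diffeomorphisms, which continues~\cite{KT}. There, a $C^1$ conjugacy is taken as given and is used to control an expansion of the ratio distortion of long iterates. Exact relations between consecutive scales give a Denjoy-type inequality without any arithmetic. The Diophantine condition enters afterwards, in an estimate that improves itself. In our setting the torus has only one derivative and there are no cross-ratios, so we measure a different three-point distortion: the deviation of an orbit of the ambient map at time $0$ from the midpoint of its positions at times $\pm N$. It satisfies an exact relation between the scales $N$ and $2N$, and the part of it that this relation expands is exactly the part that the $C^1$ conjugacy controls. Two further ideas are borrowed: the elimination of intermediate orbit points, familiar from the renormalization of twist maps~\cite{Ka,M}, and the graph transform~\cite{HPS}.

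Until Subsection~\ref{ss:sharp}, constants hidden in $\Obig(\cdot)$ depend only on $d$ and on the parameters $r,k,\lambda,\delta$. Constants denoted by $C$ may depend on all the fixed data, but not on points or running indices. Lowering $r$ and raising $k$ and $\gamma$ slightly, we assume in the proof of Theorem~\ref{th:main} that these three numbers are non-integer and greater than one. We put $m=\lfloor r\rfloor$.

\section{Three-point tools}

A pair of points of $\R^d$ will be written as $u-w,\ u+w$. We give $\R^{2d}$ the norm $|(u,w)|=|u|+|w|$ and denote its closed unit ball by $B$. Derivatives are measured in the operator norms. For a non-integer $s>1$ and a map $g$ on a convex set, $[g]_s$ denotes the H\"older constant of $D^{\lfloor s\rfloor}g$ with exponent $s-\lfloor s\rfloor$, and
$$
\|g\|_0=\sup|g|,\qquad \|g\|_s=\max\bigl\{\|Dg\|_0,\dots,\|D^{\lfloor s\rfloor}g\|_0,\,[g]_s\bigr\}.
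$$
In this section we fix $\lambda\in(0,1)$ such that
\begin{equation}\label{eq:lambda}
4\lambda^{r-1}<1.
\end{equation}

For $\phi\in C^r(B,\R^d)$, write the Taylor polynomial of degree $m$ at the origin as $J\phi=P\phi+Q\phi$. Here $P\phi$ collects the monomials of degree at most one in $w$, and $Q\phi$ collects the others. On polynomials we use the norm
$$
\Bigl|\sum c_{ab}u^aw^b\Bigr|_*=\sum|c_{ab}|\,(1-\lambda)^{|b|},
$$
where $a,b$ are multi-indices. Let $\Ccal_\eps$ be the set of all $\phi$ with
$$
\phi(0)=0,\qquad [\phi]_r\le\eps,\qquad |Q\phi|_*\le\eps,\qquad |P\phi|_*\le\eps^2.
$$
By Taylor's formula, $\|\phi\|_r=\Obig(\eps)$ for $\phi\in\Ccal_\eps$, $\eps\le1$. The linear maps
$$
A_i(u,w)=\bigl(u+\tfrac i2w,\ \tfrac12w\bigr),\qquad i=-1,0,1,
$$
have norm one.

The next statement concerns five points $\xi_{-2},\dots,\xi_2$. Each of the three inner points differs from the midpoint of its neighbours by a prescribed function of these neighbours.

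\begin{proposition}\label{prop:double}
Let $\eps$ be small enough and $\phi_{-1},\phi_0,\phi_1\in\Ccal_\eps$. Put $\xi_{\pm2}=\lambda(u\pm w)$. There are $\xi_{-1},\xi_0,\xi_1\in C^r(B,\R^d)$, vanishing at the origin, such that for $i=-1,0,1$ the maps
$$
G_i=\Bigl(\frac{\xi_{i+1}+\xi_{i-1}}2,\ \frac{\xi_{i+1}-\xi_{i-1}}2\Bigr)
$$
send $B$ into $B$, and
\begin{equation}\label{eq:system}
\xi_i=\frac{\xi_{i+1}+\xi_{i-1}}2+\phi_i\circ G_i,\qquad \|G_i-\lambda A_i\|_r=\Obig(\eps).
\end{equation}
The function $\tilde\phi=\lambda^{-1}\xi_0-u$ satisfies
\begin{equation}\label{eq:contract}
\|\tilde\phi\|_r\le1,\qquad[\tilde\phi]_r\le\eps,\qquad|Q\tilde\phi|_*\le\eps.
\end{equation}
\end{proposition}

We first record a consequence of the chain rule.

\begin{lemma}\label{lemma:chain}
Let $G:B\to B$ satisfy $G(0)=0$ and $\|G-\lambda A\|_r=\Obig(\eps)$, where $A$ is linear, $|A|\le1$ and $\eps\le1$. Then for every $g\in C^r(B,\R^d)$
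\begin{gather*}
[g\circ G]_r\le\lambda^r[g]_r+\Obig(\eps\|g\|_r),\qquad \|g\circ G\|_r\le(\lambda+\Obig(\eps))\|g\|_r,\\
|J(g\circ G)-(Jg)\circ\lambda A|_*=\Obig(\eps\|g\|_r).
\end{gather*}
\end{lemma}

\begin{proof}
For $1\le i\le m$ we have
$$
D^i(g\circ G)=(D^ig\circ G)(\lambda A,\dots,\lambda A)+R_i,
$$
where every term of $R_i$ contains one factor $D^lg\circ G$ with $1\le l\le i$, and at least one derivative of $G-\lambda A$. Hence both the supremum of $R_i$ and its H\"older constant with exponent $r-m$ are $\Obig(\eps\|g\|_r)$. The three estimates follow, because the Lipschitz constant of $G$ is at most $\lambda+\Obig(\eps)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:double}]
Write $\xi_i=\lambda(u+\frac i2w)+e_i$, so that $e_{\pm2}=0$. The equations in (\ref{eq:system}) are equivalent to
\begin{equation}\label{eq:green}
\begin{pmatrix}e_{-1}\\ e_0\\ e_1\end{pmatrix}=
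\begin{pmatrix}3/2&1&1/2\\ 1&2&1\\ 1/2&1&3/2\end{pmatrix}
\begin{pmatrix}\phi_{-1}(G_{-1})\\ \phi_0(G_0)\\ \phi_1(G_1)\end{pmatrix},
\end{equation}
where each $G_i$ is a linear function of $(u,w,e)$. If $(u,w)\in B$ and $\max|e_i|\le(1-\lambda)/2$, then $G_i\in B$. On this set the right-hand side of (\ref{eq:green}) is $\Obig(\eps)$ in $C^r$, so for small $\eps$ it is a contraction in $e$. Its fixed point $e(u,w)$ vanishes at the origin, and the implicit function theorem gives $\|e\|_r=\Obig(\eps)$. This proves (\ref{eq:system}).

The middle row of (\ref{eq:green}) is the exact relation
\begin{equation}\label{eq:exact}
\tilde\phi=\lambda^{-1}\bigl(\phi_{-1}\circ G_{-1}+2\,\phi_0\circ G_0+\phi_1\circ G_1\bigr).
\end{equation}
By Lemma~\ref{lemma:chain}, $\|\tilde\phi\|_r=\Obig(\eps)$ and $[\tilde\phi]_r\le4\lambda^{r-1}\eps+\Obig(\eps^2)$. In view of (\ref{eq:lambda}), this gives the first two inequalities in (\ref{eq:contract}).

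The norm $|\cdot|_*$ is submultiplicative. Each coordinate of $\lambda(u+\frac i2w)$ has norm at most $\lambda(1+\frac{1-\lambda}2)\le1$. Therefore
$$
|(u^aw^b)\circ\lambda A_i|_*\le(\lambda/2)^{|b|}\,|u^aw^b|_*,
$$
and so $|(Q\phi_i)\circ\lambda A_i|_*\le\lambda^2\eps/4$. Since $|P\phi_i|_*\le\eps^2$, relation (\ref{eq:exact}) and Lemma~\ref{lemma:chain} give $|Q\tilde\phi|_*\le\lambda\eps+\Obig(\eps^2)\le\eps$.
\end{proof}

\begin{remark}
Proposition~\ref{prop:double} does not assert that $\tilde\phi\in\Ccal_\eps$, since the part $P\phi$ can grow. For instance, (\ref{eq:exact}) multiplies a small term proportional to $u$ by about four. This part will be controlled by the next statement.
\end{remark}

\begin{proposition}\label{prop:pin}
For every $\eps>0$ there is $\eta_0(\eps)>0$ with the following property. Suppose that $\phi(0)=0$, $\|\phi\|_r\le1$, and every point $(u,0)$ with $|u|\le\frac12$ lies within distance $\eta_0$ of a point of $B$ at which $|D\phi|\le\eta_0$. Then $|P\phi|_*\le\eps^2$.
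\end{proposition}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta_0\to0$. As $r>m$, a subsequence converges in $C^m(B)$. Its limit satisfies $\phi(0)=0$, $|P\phi|_*\ge\eps^2$, and $D\phi(u,0)=0$ for $|u|\le\frac12$. Then $\phi(u,0)$ and $\partial_w\phi(u,0)$ vanish for $|u|\le\frac12$, so $P\phi=0$. This is a contradiction.
\end{proof}

\section{Invariant tori}

\subsection{Preparations}

Let $F$ and $K$ be as in Theorem~\ref{th:main}. We begin by choosing a smooth angle coordinate in which the linearized motion along the torus is almost uniform.

\begin{lemma}\label{lemma:angle}
For every $\eta\in(0,\frac14)$ there are an open neighbourhood $U$ of $K(\T^d)$, a $C^\infty$ map $x:U\to\T^d$ and an integer $N_0\ge1$ with the following properties.
\begin{enumerate}
\item[(a)] The map $\psi=x\circ K$ has a lift $\id+v$ with $v$ periodic and $\|Dv\|_0\le\eta$.
\item[(b)] Put $x_n=x\circ F^n$, and let $N\ge N_0$. Then $(x_{-N},x_N)$ and $(x_0,x_N)$ are local diffeomorphisms at each point of $K(\T^d)$. If $X\in T_{K(\theta)}M$ and $Dx_{\pm N}X=u\pm w$, then
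$$
\bigl|Dx_nX-u-\tfrac nNw\bigr|\le\eta(|u|+|w|),\qquad|n|\le N.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta'=\eta/20$. Extend $K^{-1}$ to a $C^1$ map from a neighbourhood of $K(\T^d)$ to $\T^d$, and approximate the extension in $C^1$ by a smooth map $x$. This gives (a), even with $\eta'$ in place of $\eta$.

The kernel of $Dx$ is transverse to the torus, so we may choose $L$ with values in this kernel. Iterating (\ref{eq:T}), we get $DF^nL(\theta)=L(\theta+n\rho)+DK(\theta+n\rho)T_n(\theta)$, where $T_n=n\bar T+o(|n|)$ uniformly in $\theta$ as $|n|\to\infty$. Choose $N_0$ so that
$$
\bigl|T_n(N\bar T)^{-1}-\tfrac nNI\bigr|\le\eta'\qquad\text{for } N\ge N_0,\ |n|\le N.
$$
Every $X\in T_{K(\theta)}M$ has the form $X=DK\,a+L\,(N\bar T)^{-1}b$, and then
$$
Dx_nX=D\psi(\theta+n\rho)\bigl(a+T_n(N\bar T)^{-1}b\bigr).
$$
This vector differs from $a+\frac nNb$ by at most $3\eta'(|a|+|b|)$. Taking $n=\pm N$, we find $|u-a|+|w-b|\le6\eta'(|a|+|b|)$. Hence the map $X\mapsto(u,w)$ is invertible, and the inequality in (b) holds with the constant $9\eta'/(1-6\eta')\le\eta$. The case $n=0$ of this inequality shows that $(Dx_0,Dx_N)$ is invertible too.
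\end{proof}

The lift in (a) is also denoted by $\psi$; it is a diffeomorphism. We put $f(y)=\psi(\psi^{-1}(y)+\rho)$, which is the dynamics on the torus read in the coordinate $x$.

Let $N\ge N_0$ and $\sigma>0$. An {\em $(N,\sigma)$-chart at $\theta$} is a $C^r$ map $Z:B\to M$ such that $Z(0)=K(\theta)$, $F^nZ(B)\subset U$ for $|n|\le N$, and the continuous functions $Y_n:B\to\R^d$ defined by
$$
x_n\circ Z=\psi(\theta+n\rho)+\sigma Y_n \pmod{\Z^d},\qquad Y_n(0)=0,
$$
satisfy $Y_{\pm N}(u,w)=u\pm w$. Thus a chart parametrizes orbit segments by their two end positions. Its {\em distortion} is $\phi=Y_0-u$.

We will use twice the uniqueness of lifts, in the following form. Suppose that two continuous maps of a connected space agree at one point and have the same composition with a map $\Pi$. If $\Pi$ is locally injective at each point of the image of one of them, then the two maps coincide.

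\begin{lemma}\label{lemma:trace}
Let $Z$ be an $(N,\sigma)$-chart at $\theta$. For $t\in\R^d$, $|t|\le\frac12$, define $p(t)=(u,w)$ by
\begin{equation}\label{eq:p}
u\pm w=t+\sigma^{-1}\bigl(v(\theta\pm N\rho+\sigma t)-v(\theta\pm N\rho)\bigr).
\end{equation}
Then $|p(t)-(t,0)|\le\eta$, and for $|n|\le N$ we have
\begin{gather}
\sigma Y_n(p(t))=\psi(\theta+n\rho+\sigma t)-\psi(\theta+n\rho),\label{eq:trace}\\
\bigl|D\bigl(Y_n-u-\tfrac nNw\bigr)(p(t))\bigr|\le\eta.\label{eq:Dtrace}
\end{gather}
\end{lemma}

\begin{proof}
The first estimate follows from $\|Dv\|_0\le\eta$; in particular, $p(t)\in B$. The maps $t\mapsto K(\theta+\sigma t)$ and $t\mapsto Z(p(t))$ agree at $t=0$ and have the same composition with $(x_{-N},x_N)$. Hence they coincide, which gives (\ref{eq:trace}). Now (\ref{eq:Dtrace}) is Lemma~\ref{lemma:angle}(b) at the point $K(\theta+\sigma t)$.
\end{proof}

We also need some standard facts about H\"older spaces. For a continuous periodic function $g$ on $\R^d$, let $\Delta_lg$, $l\ge0$, be its smooth dyadic (Littlewood--Paley) blocks. For $l\ge1$ the frequencies of $\Delta_lg$ lie in $2^{l-1}\le|\nu|\le2^{l+1}$. Put $S_l=\Delta_0+\dots+\Delta_l$. These operators commute with translations and derivatives. Let $\omega(g,t)$ be the supremum of the norms of the finite differences of $g$ of order $m+1$ with step of length at most $t$. Then $\|S_lg\|_0=\Obig(\|g\|_0)$, and the inequalities of Bernstein and Jackson give
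\begin{equation}\label{eq:BJ}
[\Delta_lg]_r=\Obig(2^{lr}\|\Delta_lg\|_0)\quad(l\ge0),\qquad \|\Delta_lg\|_0=\Obig(\omega(g,2^{-l}))\quad(l\ge1).
\end{equation}
If $\|\Delta_lg\|_0\le C2^{-ls}$ for a non-integer $s>0$, then $g\in C^s$. For these facts see~\cite{N}.

Finally, let $g\in C^r(B,\R^d)$, and let $p:\{|t|\le\frac12\}\to B$ be a $C^r$ map with $\|Dp\|_0\le2$. The composition and interpolation inequalities of~\cite[Appendix~A]{Ho} give
\begin{equation}\label{eq:tame}
[g\circ p]_r=\Obig\bigl(\|g\|_r(1+[p]_r)\bigr).
\end{equation}

\subsection{Statements that hold for every frequency}

Put $N_j=2^jN_0$.

\begin{lemma}\label{lemma:induction}
Let $\lambda$ satisfy (\ref{eq:lambda}), let $\eps$ be as in Proposition~\ref{prop:double}, and let $\eta\le\eta_0(\eps)$. There is $\sigma_0>0$ such that for every $j\ge0$ and every $\theta$ there exists an $(N_j,\lambda^j\sigma_0)$-chart at $\theta$ with distortion in $\Ccal_\eps$ and with
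\begin{equation}\label{eq:growth}
\|Y_n\|_r\le2(1+c_0\eps)^j,\qquad|n|\le N_j.
\end{equation}
The constant $c_0$ depends only on $d,r,\lambda$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lemma:trace} with $n=0$ and Proposition~\ref{prop:pin}, the distortion of any chart satisfies $|P\phi|_*\le\eps^2$ as soon as $\|\phi\|_r\le1$. So a distortion belongs to $\Ccal_\eps$ whenever it satisfies the three inequalities (\ref{eq:contract}).

Let $j=0$. By the inverse function theorem and compactness, $(N_0,\sigma_0)$-charts exist at all $\theta$ when $\sigma_0$ is small. The linear parts of the functions $Y_n$ obey (\ref{eq:Dtrace}) with $t=0$. The remainders tend to zero in $C^r(B)$ as $\sigma_0\to0$, uniformly in $\theta$, because $r>1$. Hence (\ref{eq:contract}) and (\ref{eq:growth}) hold for small $\sigma_0$.

Suppose that the lemma holds for $j$. Put $N=N_j$ and $\sigma=\lambda^j\sigma_0$. For $i=-1,0,1$, let $Z_i$ be the chart at $\theta+iN\rho$, with functions $Y^i_n$ and distortion $\phi_i$. Take $\xi_i$ and $G_i$ from Proposition~\ref{prop:double}, so that
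$$
Y^i_{-N}\circ G_i=\xi_{i-1},\qquad Y^i_0\circ G_i=\xi_i,\qquad Y^i_N\circ G_i=\xi_{i+1}.
$$
Define $Z=Z_0\circ G_0$. We claim that
\begin{equation}\label{eq:glue}
F^{iN}\circ Z=Z_i\circ G_i,\qquad i=\pm1.
\end{equation}
Indeed, the maps $Z$ and $F^{-iN}\circ Z_i\circ G_i$ agree at the origin. The composition of either of them with $\Pi=(x_0,x_{iN})$ equals
$$
\bigl(\psi(\theta)+\sigma\xi_0,\ \psi(\theta+iN\rho)+\sigma\xi_i\bigr).
$$
Up to an additive constant, $\Pi\circ Z_0=\sigma(u+\phi_0,\,u+iw)$, and this map has an invertible derivative for small $\eps$. So $\Pi$ is a local diffeomorphism at each point of $Z_0(B)$, and (\ref{eq:glue}) follows from the uniqueness of lifts.

By (\ref{eq:glue}), $Z$ is a $(2N,\lambda\sigma)$-chart at $\theta$, with functions
$$
Y_{iN+n}=\lambda^{-1}Y^i_n\circ G_i,\qquad|i|\le1,\quad|n|\le N.
$$
Its distortion is $\tilde\phi$, which satisfies (\ref{eq:contract}). Lemma~\ref{lemma:chain} gives $\|Y_{iN+n}\|_r\le(1+c_0\eps)\|Y^i_n\|_r$, and the induction is complete.
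\end{proof}

The following statement plays the role of a Denjoy-type inequality. Its strength lies in the size $N^{-\delta}$ of the charts, since $\delta$ is small when $r$ is large.

\begin{proposition}\label{prop:denjoy}
Let $\delta>2/(r-1)$, and let $\eta$ be small enough in terms of $d,r,\delta$. Then $N_0$ in Lemma~\ref{lemma:angle} can be chosen so that for every $N=N_j$ and every $\theta$ there is an $(N,N^{-\delta})$-chart at $\theta$ with
\begin{equation}\label{eq:denjoy}
\bigl\|Y_n-u-\tfrac nNw\bigr\|_r\le2\eta,\qquad|n|\le N.
\end{equation}
\end{proposition}

\begin{proof}
Choose $\lambda>2^{-\delta}$ satisfying (\ref{eq:lambda}), and put $\beta=\min\{1,r-1\}$. Choose $\eps$ as in Proposition~\ref{prop:double} and so small that
$$
(1+c_0\eps)(2^{-\delta}/\lambda)^\beta<1.
$$
Let $\eta\le\eta_0(\eps)$, and let $Z$ be a chart of level $j$ from Lemma~\ref{lemma:induction}. The number $s=N_j^{-\delta}/(\lambda^j\sigma_0)=C(2^{-\delta}/\lambda)^j$ is less than one for large $j$. Then $Z(s\,\cdot)$ is an $(N_j,N_j^{-\delta})$-chart, with functions $s^{-1}Y_n(s\,\cdot)$.

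By (\ref{eq:Dtrace}), the linear parts of these functions are within $\eta$ of $u+\frac n{N_j}w$. The norms $\|\cdot\|_r$ of the remainders are at most $s^\beta\|Y_n\|_r$, which tends to zero uniformly by (\ref{eq:growth}). Thus (\ref{eq:denjoy}) holds for all $j\ge j_0$ with some $j_0$. It remains to replace $N_0$ by $N_{j_0}$.
\end{proof}

\begin{proposition}\label{prop:graph}
Let $1<k<(r+1)/2$ and $2/(r-1)<\delta<1/(k-1)$. If $\eta$ is small enough and $N_0$ is as in Proposition~\ref{prop:denjoy}, then $f^{N_0}\in C^k$.
\end{proposition}

\begin{proof}
Put $\mu=2^{-\delta}$ and $s_j=N_j^{-\delta}$. Then $s_{j+1}=\mu s_j$ and $\mu^{k-1}>\frac12$. Fix $y=\psi(\theta)$ and define
$$
e_j(a)=s_j^{-1}\bigl(f^{N_j}(y+s_ja)-f^{N_j}(y)\bigr)-a,\qquad a\in\R^d.
$$
Since $|Df^n-I|\le2\eta/(1-\eta)\le1$, we have $|e_j(a)|\le|a|$.

Let $\phi_j$ be the distortion of the $(N_j,s_j)$-chart at $\theta+N_j\rho$, so that $\|\phi_j\|_r\le2\eta$. If $|a|\le\frac14$, then $y+s_ja=\psi(\theta+s_jt)$ with $|t|\le\frac12$. By (\ref{eq:trace}), the values of $Y_{-N_j}$, $Y_0$ and $Y_{N_j}$ at $p(t)$ in this chart are
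$$
a,\qquad a+e_j(a),\qquad a+\mu\,e_{j+1}(a/\mu).
$$
Therefore $e_j=\Gcal_je_{j+1}$ for $|a|\le\frac14$, where
$$
(\Gcal_je)(a)=w(a)+\phi_j\bigl(a+w(a),w(a)\bigr),\qquad w(a)=\tfrac\mu2\,e(a/\mu).
$$

Consider functions $e$ on the ball $|a|\le R$, $R\le\frac14$, with $|e(a)|\le|a|$. For small $\eta$, the operator $\Gcal_j$ maps them to functions of the same kind on the ball $|a|\le\mu R$, and
\begin{equation}\label{eq:C0}
\|\Gcal_je-\Gcal_je'\|_0\le\tfrac\mu2(1+4\eta)\|e-e'\|_0\le\mu^k\|e-e'\|_0.
\end{equation}
If moreover $\|e\|_k\le1$, then $\|w\|_k\le\frac12\mu^{1-k}<1$. The chain rule then gives, for small $\eta$ and uniformly in $R$,
\begin{equation}\label{eq:Ck}
\|\Gcal_je\|_k\le\tfrac12\mu^{1-k}+\Obig(\eta)\le1.
\end{equation}

Apply $\Gcal_0\cdots\Gcal_{j-1}$ to $e_j$ and to the zero function, both taken on the ball $|a|\le\frac14$. By (\ref{eq:C0}) and (\ref{eq:Ck}), on the ball $|a|\le\mu^j/4$ the function $e_0$ is within $\mu^{jk}$ of a function $g$ with $\|g\|_k\le1$. Hence it is within $\Obig(\mu^{jk})$ of the Taylor polynomial of $g$ of degree $\lfloor k\rfloor\le m$. This holds for all $j$ and $y$, so $\omega(f^{N_0}-\id,t)\le Ct^k$. By (\ref{eq:BJ}), $f^{N_0}\in C^k$.
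\end{proof}

\subsection{Statements that use the arithmetic of $\rho$}

In this subsection $\rho\in D_\tau$ and $1<\gamma<r-2\tau$. Fix $\tau'>\tau$ and $\delta>2/(r-1)$ such that
\begin{equation}\label{eq:exponents}
\tau'\delta(r-1)\le r-\gamma.
\end{equation}
In particular, $\tau'\delta<1$. Fix also an even $C^\infty$ function $\chi\ge0$ supported in $[-1,1]$, with $\chi(0)>0$, and put
$$
\Acal_Ng=\sum_{|n|\le N}b_n\,g(\cdot+n\rho),\qquad b_n=\frac{\chi(n/N)}{\sum_i\chi(i/N)}.
$$

\begin{lemma}\label{lemma:average}
If $l$ is large enough and $N\ge2^{l\tau'}$, then every continuous periodic function $g$ satisfies $\|\Delta_lg\|_0\le2\|\Delta_l(g-\Acal_Ng)\|_0$.
\end{lemma}

\begin{proof}
Summation by parts, repeated $q$ times, gives for $0<|\nu|\le2^{l+1}$
$$
\Bigl|\sum_nb_ne^{2\pi in\nu\cdot\rho}\Bigr|\le C\bigl(N\,\dist(\nu\cdot\rho,\Z)\bigr)^{-q}\le C2^{-lq(\tau'-\tau)}.
$$
The block $\Delta_lg$ has $\Obig(2^{ld})$ Fourier coefficients, each bounded by $\|\Delta_lg\|_0$. If we fix $q>d/(\tau'-\tau)$, then $\|\Acal_N\Delta_lg\|_0\le\frac12\|\Delta_lg\|_0$ for large $l$. The lemma follows, since $\Acal_N$ commutes with $\Delta_l$.
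\end{proof}

For a non-negative summable sequence $a=(a_l)_{l\ge0}$ define
$$
(\Hcal a)_l=\sum_{i\le l}2^{(i-l)r}a_i+\sum_{i>l}a_i.
$$

\begin{proposition}\label{prop:improve}
Let $\eta$ be small enough and $a_l=\|\Delta_lv\|_0$. Then
\begin{equation}\label{eq:improve}
a_l\le c_1\eta\,(\Hcal a)_l+C2^{-l\gamma},\qquad l\ge0,
\end{equation}
where $c_1$ depends only on $d$ and $r$.
\end{proposition}

\begin{proof}
Since $v\in C^1$, we have $a_l\le C2^{-l}$. As the constant $C$ in (\ref{eq:improve}) may be enlarged, it suffices to consider large $l$. Choose $N=N_j$ with $2^{l\tau'}\le N<2^{l\tau'+1}$, and put $\sigma=N^{-\delta}$. By (\ref{eq:exponents}),
\begin{equation}\label{eq:scales}
(m+1)2^{-l}\le\sigma/2,\qquad\sigma^{1-r}2^{-lr}\le C2^{-l\gamma}.
\end{equation}

Take the chart of Proposition~\ref{prop:denjoy} at an arbitrary $\theta$, and set $\Phi=Y_0-\sum b_nY_n$. Because $\sum b_n=1$ and $\sum nb_n=0$, the terms $u+\frac nNw$ cancel, and (\ref{eq:denjoy}) gives $\|\Phi\|_r\le4\eta$. For the function $V=v-\Acal_Nv$, identity (\ref{eq:trace}) yields
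$$
V(\theta+\sigma t)-V(\theta)=\sigma\,\Phi(p(t)),\qquad|t|\le\tfrac12.
$$

Define $p_l$ by formula (\ref{eq:p}) with $S_lv$ in place of $v$. Then $p_l(0)=0$ and $\|Dp_l\|_0\le1+\Obig(\eta)\le2$, so $p_l$ takes values in $B$. Also,
$$
\|p-p_l\|_0=\Obig\Bigl(\sigma^{-1}\sum_{i>l}a_i\Bigr),\qquad
[p_l]_r=\Obig\Bigl(\sigma^{r-1}\sum_{i\le l}2^{ir}a_i\Bigr),
$$
where the second estimate uses (\ref{eq:BJ}).

By (\ref{eq:scales}), a finite difference of $V$ of order $m+1$ at $\theta$, with step at most $2^{-l}$, involves only points $\theta+\sigma t$ with $|t|\le\frac12$. Its norm is therefore
$$
\Obig\Bigl(\sigma\|\Phi\circ p-\Phi\circ p_l\|_0+\sigma\,(2^{-l}/\sigma)^r\,[\Phi\circ p_l]_r\Bigr).
$$
The first term is at most $4\eta\sigma\|p-p_l\|_0$, and the second is estimated by (\ref{eq:tame}). Since $\theta$ is arbitrary,
$$
\omega(V,2^{-l})=\Obig\bigl(\eta\,(\Hcal a)_l+\eta\,\sigma^{1-r}2^{-lr}\bigr).
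$$
By Lemma~\ref{lemma:average} and (\ref{eq:BJ}), $a_l\le2\|\Delta_lV\|_0=\Obig(\omega(V,2^{-l}))$. All the implicit constants in this proof depend only on $d$ and $r$, so (\ref{eq:improve}) follows from (\ref{eq:scales}).
\end{proof}

\subsection{Proof of Theorem~\ref{th:main} and of the Corollary}

By Lemma~\ref{lemma:angle}(b), the map $(x_0,x_{N_0})$ is a $C^r$ coordinate system near each point of the torus. In these coordinates $K(\theta)$ becomes $(\psi(\theta),\psi(\theta+N_0\rho))$, and the torus becomes the graph of $f^{N_0}$. Given $k<(r+1)/2$, choose $\delta$, $\eta$ and $N_0$ as in Proposition~\ref{prop:graph}. Then $f^{N_0}\in C^k$, which proves (i). The coordinate $x$ depends on $k$, but the conclusion does not involve it.

For (ii) it is enough to show that $v\in C^\gamma$ for one choice of $\eta$. The operator $\Hcal$ preserves inequalities between sequences. For $0<s<r$ it maps the sequence $(2^{-ls})$ to a sequence bounded by $h_s2^{-ls}$, where $h_s$ depends only on $r$ and $s$. Choose $\eta$ so small that Proposition~\ref{prop:improve} applies and $c_1\eta\max\{h_1,h_\gamma\}\le\frac12$. Start from $a_l\le C2^{-l}$ and substitute $n$ times into (\ref{eq:improve}). This gives
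$$
a_l\le2^{-n}C2^{-l}+2C2^{-l\gamma}.
$$
Letting $n\to\infty$, we obtain $a_l\le2C2^{-l\gamma}$. Hence $v\in C^\gamma$, and so $K\in C^\gamma$. \qed

\begin{remark}
The torsion hypothesis cannot be dropped from (i), because every $C^1$ Lagrangian torus is invariant under the identity map. We do not know whether it can be dropped from (ii).
\end{remark}

\begin{proof}[Proof of the Corollary]
Let $f$ be the circle homeomorphism induced on $\Gamma$ through the first coordinate. In case (a), Arnaud's theorem~\cite{A2} states that $\Gamma$ is the graph of a $C^1$ function. Then $f$ is a minimal $C^1$ diffeomorphism, and the Birkhoff sums of $\log f'$ are uniformly bounded. By the Gottschalk--Hedlund theorem, $f$ has a continuous positive invariant density, so it is $C^1$-conjugate to the rotation (see~\cite[Chapter~IV]{H1}). In case (b), $f$ is a $C^s$ diffeomorphism with $\rho\in D_\tau$ and $s>1+\tau$, and every such diffeomorphism is $C^1$-conjugate to the rotation~\cite{KO}.

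In both cases $\Gamma$ has a $C^1$ parametrization $K$ satisfying (\ref{eq:K}), whose first component $\psi$ is a diffeomorphism. Write $F=(F_1,F_2)$ in the coordinates $(x,y)$ and take $L=(0,1/\psi')$. Then
$$
T(\theta)=\frac{\partial_yF_1(K(\theta))}{\psi'(\theta)\,\psi'(\theta+\rho)},
$$
which has constant sign by the twist condition. So $K$ is a KAM torus, and Theorem~\ref{th:main}(i) applies.
\end{proof}

\subsection{Proof of Theorem~\ref{th:sharp}}\label{ss:sharp}

We use Herman's correspondence between circle maps and invariant curves~\cite{H2}. For a lift $\psi$ of an orientation-preserving $C^1$ circle diffeomorphism, put
$$
f_\psi(y)=\psi(\psi^{-1}(y)+\rho),\qquad g_\psi=f_\psi+f_\psi^{-1}-2\,\id.
$$
The area-preserving twist map $F(x,y)=(x+y+g_\psi(x),\,y+g_\psi(x))$ satisfies (\ref{eq:K}) with $K(\theta)=(\psi(\theta),\psi(\theta)-\psi(\theta-\rho))$. This is a KAM torus by the computation just made, and its image is the graph of $\id-f_\psi^{-1}$. So we need $\psi$ such that $g_\psi\in C^r$, while $\psi\notin C^\gamma$ for $\gamma>r-2\tau$ and $f_\psi\notin C^k$ for $k>r-\tau$.

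Let $\mathcal X$ be the closure of $\{(\psi,g_\psi):\psi\in C^\infty\}$ in the product of the space of lifts of $C^1$ diffeomorphisms with $C^r(\T^1)$. It is a Baire space, and all its elements have the form $(\psi,g_\psi)$. For non-integer $\gamma$ and $k$, the subsets $\{[\psi]_\gamma\le n\}$ and $\{[f_\psi]_k\le n\}$ are closed. It is therefore enough to approximate each smooth $\psi$, in the topology of $\mathcal X$, by smooth $\tilde\psi$ with $[\tilde\psi]_\gamma$ and $[f_{\tilde\psi}]_k$ arbitrarily large, for given $\gamma>r-2\tau$ and $k>r-\tau$.

Since $\rho$ is Diophantine, there are a constant $\kappa>0$ and a periodic function $b\in C^\infty$ such that
\begin{equation}\label{eq:b}
1+b(\theta+\rho)-b(\theta)=\frac\kappa{\psi'(\theta)\,\psi'(\theta+\rho)}.
\end{equation}
Let $q\to\infty$ along a sequence on which $\dist(q\rho,\Z)$ is comparable to $q^{-\tau}$. Put $\alpha=q^{2\tau-r}/\log q$ and
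\begin{gather*}
\xi(\theta)=\alpha\sin2\pi q\theta,\qquad e(\theta)=\xi(\theta+\rho)-\xi(\theta),\\
\zeta=\theta+\xi(\theta),\qquad\tilde\psi(\theta)=\psi\bigl(\zeta+b(\zeta)e(\theta)\bigr).
\end{gather*}
As $\alpha q\to0$, we have $\tilde\psi\to\psi$ in $C^1$.

In the rest of the proof, $\Obig(A)$ denotes a function whose derivative of order $i$ is bounded by $C_iAq^i$ for every $i\ge0$, with $C_i$ independent of $q$. The derivatives of order $i\ge1$ of $\zeta$, $\tilde\psi$ and $\tilde\psi^{-1}$ are bounded by $C_iq^{i-1}$, so composition with these maps preserves the notation.

The function $e$ is a sinusoid of frequency $q$, with amplitude comparable to $\alpha q^{-\tau}$. Both $e(\theta\pm\rho)-e(\theta)$ and $e^2$ are $\Obig(\alpha q^{-2\tau})$. Consequently,
\begin{align*}
f_{\tilde\psi}^{\pm1}(\tilde\psi(\theta))&=\tilde\psi(\theta\pm\rho)=\psi\bigl(\zeta\pm\rho+(b(\zeta\pm\rho)\pm1)e\bigr)+\Obig(\alpha q^{-2\tau}),\\
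f_\psi^{\pm1}(\tilde\psi(\theta))&=\psi\bigl(\zeta\pm\rho+b(\zeta)e\bigr).
\end{align*}
Subtracting and using (\ref{eq:b}), we get
\begin{equation}\label{eq:cancel}
\bigl(f_{\tilde\psi}^{\pm1}-f_\psi^{\pm1}\bigr)(\tilde\psi(\theta))=\pm\frac{\kappa\,e(\theta)}{\psi'(\zeta)}+\Obig(\alpha q^{-2\tau}).
\end{equation}
The main terms cancel in the sum, so $g_{\tilde\psi}-g_\psi=\Obig(q^{-r}/\log q)$. By interpolation, this difference tends to zero in $C^r$. Thus $\tilde\psi\to\psi$ in $\mathcal X$.

The function $\tilde\psi-\psi$ takes values of alternating sign, and of size at least $\alpha/C$, at the successive extrema of $\xi$. By (\ref{eq:cancel}), $f_{\tilde\psi}-f_\psi$ takes values of alternating sign, and of size at least $\alpha q^{-\tau}/C$, at the images under $\tilde\psi$ of the successive extrema of $e$. So each of these two periodic functions has a zero in every interval of length $C/q$. By Rolle's theorem, any such function $g$ satisfies $\|g\|_0\le Cq^{-s}[g]_s$ for non-integer $s>1$. Hence
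$$
[\tilde\psi-\psi]_\gamma\ge\frac{q^{\gamma+2\tau-r}}{C\log q}\to\infty,\qquad
[f_{\tilde\psi}-f_\psi]_k\ge\frac{q^{k+\tau-r}}{C\log q}\to\infty.
$$
The closed sets above are therefore nowhere dense. Baire's theorem, applied along sequences $\gamma\downarrow r-2\tau$ and $k\downarrow r-\tau$, completes the proof. \qed

\end{document}
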